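\documentclass[12pt]{amsart}
\usepackage{amssymb,geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem*{thmno}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\def\A{\mathbf A}\def\Q{\mathbf Q}\def\R{\mathbf R}
\def\cE{\mathcal E}\def\cM{\mathcal M}\def\cX{\mathcal X}
\def\fE{\mathfrak E}\def\fg{\mathfrak g}\def\fp{\mathfrak p}\def\fn{\mathfrak n}
\def\nm{|\cdot|}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\disc}{disc}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Toroidal automorphic forms on $\GL(n)$]{Toroidal automorphic forms on $\GL(n)$ over number fields and periods over compact flats}
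\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the toroidal automorphic forms on $\PGL_n$, for all $n\ge3$, over any number field and at all levels and archimedean types. They are derivatives of Eisenstein series of type $(n-1,1)$ at zeros of partial Hecke $L$-series, trivial zeros included. The reduction to these Eisenstein series needs only the tori with prescribed behaviour at finitely many primes.

For cusp forms over $\Q$ we prove more: a non-zero Maass cusp form has itself a non-zero period over some packet of compact maximal flats. In contrast with $n=2$, no $L$-value is an obstruction.

The proofs use Poisson summation on the space of matrices to recover Fourier coefficients from toroidal integrals.
\end{abstract}

\maketitle

\section{Introduction}

Hecke's formula expresses the integral of an Eisenstein series over a non-split torus of $\GL_2$ as the zeta function of a quadratic field. This led Zagier \cite{Zag} to study \emph{toroidal} automorphic forms, whose integrals over all translates of all such tori vanish. Cornelissen and Lorscheid \cite{CL} described them over any number field in terms of Eisenstein series at zeros of $L$-series and cuspidal representations with $L(\pi,1/2)=0$. They ask \cite[Remark 1.3]{CL} what happens for $\GL_n$. There, Hecke's formula is available only for Eisenstein series of type $(n-1,1)$ (Wielonsky \cite{Wie}), and no analogue of Waldspurger's formula is known.

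This paper answers the question for all $n\ge3$. Let $F$ be a number field and $\chi$ a quasi-character of its idele class group, with $|\chi|=\nm^{\Re\chi}$. Write $L(\chi)$ for the completed $L$-series, and $L_E(\chi)=L(\chi\circ N_{E/F})$. Orders of vanishing and Laurent coefficients refer to the family $\chi\nm^s$ at $s=0$. Let $\cE_j(\Phi,\chi)$ be the $j$-th Laurent coefficient of the Eisenstein series \eqref{eis} attached to a Schwartz--Bruhat function $\Phi$ on $\A^n$.

Let $\fE$ be the set of degree $n$ field extensions of $F$ with prescribed completions at finitely many (possibly no) finite places. For a finite set $\Sigma$ of places, let $e_E(\chi,\Sigma)$ be the number of $v\in\Sigma$ such that every local factor of $L_E$ above $v$ has a pole at $\chi$, and put
\[
M(\chi,\Sigma)=\min_{E\in\fE}\bigl(\ord L_E(\chi)+e_E(\chi,\Sigma)\bigr).
\]

\begin{thmno} Let $n\ge3$.
\begin{enumerate}
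\item \textup{(cf.\ Theorems \ref{min} and \ref{mineis})} An automorphic form on $\PGL_n$ that is toroidal for all $E\in\fE$ is a linear combination of the $\cE_j(\Phi,\chi)$.
\item \textup{(cf.\ Theorem \ref{toreis})} The space of these forms is spanned by the following forms and their images under $g\mapsto{}^tg^{-1}$: the $\cE_j(\Phi,\chi)$ with $\Re\chi\le\frac12$ and $j<M(\chi,\Sigma)$, where $\Phi_v$ vanishes near $0$ for all $v\in\Sigma$.
\item \textup{(cf.\ Theorem \ref{zeros})} If $0<\Re\chi\le\frac12$, then $M(\chi,\Sigma)\le\ord L(\chi)$, with equality for $n=3,4$. If $\Re\chi\le0$ and $\fE$ consists of all fields of degree $n$, then $M(\chi,\Sigma)$ is the order of the $L$-series $L^\Sigma(\chi)$ deprived of its factors in $\Sigma$, except that for $\chi^n=1\ne\chi$ it is the minimum of this order and $|\Sigma|-1$.
\item \textup{(cf.\ Theorem \ref{flats})} Let $F=\Q$. Every non-zero Maass cusp form on $\PGL_n$, of any level, has non-zero period over some packet of compact maximal flats attached to a totally real field in $\fE$.
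\end{enumerate}
\end{thmno}

Local conditions can force the Galois group to be $S_n$ and can exclude any finite set of fields. So each non-vanishing statement holds for infinitely many $S_n$-fields.

\begin{remark}
Part (4) does not follow from part (1), which gives a non-zero period only for some archimedean translate of the form. For $n=2$ one passes between the two by local multiplicity one, which fails for $n\ge3$. Closed geodesics are treated by Katok and Sarnak \cite{KS}. In higher rank, Michels \cite{Mic} studies flat periods on compact quotients as the form varies; here the form is fixed.
\end{remark}

\begin{remark}
Trivial zeros contribute for $n=2$ as well. For example, the holomorphic Eisenstein series of weight $6$ is toroidal because $\zeta(-2)=0$. Such forms occur where a local principal series is reducible, and they are missing from the list in \cite{CL}.
\end{remark}

\begin{remark}
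Two questions are not settled here. First, for $n\ge5$, equality in part (3) amounts to the holomorphy of all $L_E(\chi)/L(\chi)$, the twisted Dedekind conjecture. For $F=\Q$ this follows from Artin's conjecture, of which proofs have recently been announced (see \cite{Liu}); we do not use them. Second, we do not prove part (1) when $\fE$ is replaced by a single field.
\end{remark}

\begin{remark}
Poisson summation with a test function of elliptic support is the simple trace formula for Lie algebras \cite{Wald,Cha}. Integrating the kernel against an Eisenstein series, as in Section \ref{szeros}, goes back to Jacquet and Zagier \cite{JZ}; for $\GL_n$ see Yang \cite{Yang} and Cheng \cite{Che}. The test functions of Lemma \ref{local} are modelled on those of Rodier \cite{Rod}. Section \ref{smin} uses the standard exchange of roots; compare \cite{MS} for Fourier coefficients of minimal representations. The main new step is Proposition \ref{key}.
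\end{remark}

\section{Definition of toroidal and minimal automorphic forms}

\begin{notation}
Let $\A$ be the adeles of $F$ and $\psi$ a non-trivial character of $F\backslash\A$. At a finite place, $O_v$, $\varpi$, $q$ denote the integers, a uniformizer and the residue cardinality. Put $G=\PGL_n$ with $n\ge3$, and $\fg=\mathrm{Mat}_n$. Let $K$ be the standard maximal compact subgroup. We write $[H]=H(F)\backslash H(\A)$, $e_{ij}$ for matrix units, $u_{ij}(x)=1+xe_{ij}$ and $d(y)=\diag(y,1,\dots,1)$.

Let $\mathcal C$ be the space of smooth functions of uniform moderate growth on $[G]$, with right translation $\rho$. Automorphic forms are $K$-finite. Put $\varphi^*(g)=\varphi({}^tg^{-1})$.
\end{notation}

\begin{df}
Fix a finite set $S_0$ of finite places and \'etale $F_v$-algebras $E_v$ of degree $n$ for $v\in S_0$. Let $\fE$ be the set of degree $n$ fields with these completions. A function $\varphi\in\mathcal C$ is \emph{$\fE$-toroidal} if
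\[
\varphi_T(g):=\int_{[T]}\varphi(tg)\,dt=0
\]
for all $g\in G(\A)$ and all maximal tori $T$ with $T(F)=E^\times/F^\times$, $E\in\fE$. This property is preserved by $\rho$ and by $\varphi\mapsto\varphi^*$.
\end{df}

\begin{notation}
Let $N$ be the unipotent radical of the parabolic subgroup of type $(1,n-2,1)$, and $Z$ its centre. For $\omega=(\alpha,\beta)$, with $\alpha$ a column and $\beta$ a row of length $n-2$, put
\[
\psi_\omega(\nu)=\psi(x\alpha+\beta z)\ \text{ for }\ \nu=\begin{pmatrix}1&x&*\\&1&z\\&&1\end{pmatrix},
\qquad \varphi_\omega(g)=\int_{[N]}\varphi(\nu g)\overline{\psi_\omega(\nu)}\,d\nu .
\]
For $l=\diag(a,t,b)$ with $t\in\GL_{n-2}$ we have $\psi_\omega(l\nu l^{-1})=\psi_{\omega^l}(\nu)$, where $\omega^l=(at^{-1}\alpha,\beta tb^{-1})$. We identify $t$ with $\diag(1,t,1)$.
\end{notation}

\begin{df}
We call $\omega$ \emph{non-degenerate} if $\alpha\ne0$ and $\beta\neq0$. We call $\varphi$ \emph{minimal} if $\varphi_\omega=0$ for all non-degenerate rational $\omega$.
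\end{df}

\section{Toroidal integrals of Eisenstein series: Hecke's formula at all levels}

\begin{notation}
For $\Phi=\otimes\Phi_v$ on the row space $\A^n$, put
\begin{equation}\label{eis}
\cE(g,\Phi,\chi)=\chi(\det g)\int_{F^\times\backslash\A^\times}\sum_{x\in F^n\setminus0}\Phi(zxg)\chi(z)^n\,d^\times z .
\end{equation}
This converges for $\Re\chi>1$ and continues meromorphically. It has at most simple poles, at $\chi^n=1$ and $\chi^n=\nm^n$, and the residues are the multiples of the characters of $[G]$. Moreover $\cE(\Phi,\chi)=\cE(\widehat\Phi,\chi^\vee)^*$, where $\chi^\vee=\chi^{-1}\nm$ \cite[I, \S4]{JS}. Let $\cM_\chi$ be the span of the $\cE_j(\Phi,\chi)$ with $\Phi$ $K$-finite, and $\cM=\sum_\chi\cM_\chi$.

The series \eqref{eis} is induced from the space $I(\chi)$ of functions with $f(pg)=\chi(p_{nn}^{-n}\det p)f(g)$ for $p$ in the parabolic subgroup of type $(n-1,1)$. Identifying $F^n$ with $E$ and unfolding gives the formula of Hecke and Wielonsky: for a constant $c>0$,
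\begin{equation}\label{hecke}
\cE(\Phi,\chi)_T(g)=c\,\chi(\det g)\int_{\A_E^\times}\Phi(xg)\chi(N_{E/F}x)\,d^\times x .
\end{equation}
\end{notation}

We use the following local facts \cite{HL,Zel,Gou}. Let $\Re\chi<1$. If $L(\chi_v^n)$ has no pole, then $I(\chi_v)$ is irreducible, and we put $D_v=I(\chi_v)$. Otherwise $I(\chi_v)$ has length two, and its only irreducible submodule $D_v$ is finite-dimensional: it consists of homogeneous polynomials in the last row, times $\chi_v\circ\det$. For $\Re\chi>0$, the module $I(\chi_v)$ has no non-zero finite-dimensional submodule.

\begin{thm}\label{toreis}
The $\fE$-toroidal forms in $\cM$ are spanned by the $\cE_j(\Phi,\chi)$ and $\cE_j(\Phi,\chi)^*$, where $\Re\chi\le\frac12$, $\Sigma$ is a finite set of places, $\Phi_v$ vanishes near $0$ for $v\in\Sigma$, and $j<M(\chi,\Sigma)$.
\end{thm}

\begin{proof}
We first treat a single $\cM_\chi$. By the functional equation we may assume $\Re\chi\le\frac12$. Put $\chi_s=\chi\nm^s$, and let $R$ be the ring of holomorphic germs at $s=0$.

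\medskip
\emph{Local lattices.} Let $J_v^+$ be the $R$-module of $K_v$-finite holomorphic sections of $I(\chi_{s,v})$. Let $J_v$ be the submodule generated by the sections
\[
f_{\Phi_v}(g)=L(\chi_{s,v}^n)^{-1}\chi_{s,v}(\det g)\int_{F_v^\times}\Phi_v((0,\dots,0,z)g)\chi_{s,v}(z)^n\,d^\times z .
\]
The $\Phi_v$ that vanish near $0$ generate $L(\chi_{s,v}^n)^{-1}J_v^+$. Hence $J_v$ is the inverse image of $D_v$ in $J_v^+$. In the reducible case, $sJ_v^+/sJ_v$ is the only irreducible submodule of $J_v/sJ_v$. Indeed, by the local functional equation, $\Phi_v\mapsto\widehat\Phi_v$ identifies $J_v/sJ_v$ with $I(\chi_v^\vee)$ twisted by $g\mapsto{}^tg^{-1}$.

Fix $E$. The local integral in \eqref{hecke} at $g=1$, divided by the factors of $L_E(\chi_s)$ above $v$, defines a linear form $\ell_v\colon J_v\to R$. By Tate's local theory, its value at $s=0$ is a non-zero distribution in $\Phi_v$. This distribution is supported at $0$ exactly when all those factors have a pole. Put $J_{E,v}=J_v^+$ in that case, and $J_{E,v}=J_v$ otherwise. In both cases $\ell_v$ maps $J_{E,v}$ to $R$ and is non-zero on the only irreducible submodule of $J_{E,v}/sJ_{E,v}$. Consequently, a global meromorphic section $f$ lies in $J_E=\otimes' J_{E,v}$ if and only if $\ell=\otimes\ell_v$ is holomorphic on all its Hecke translates.

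\medskip
\emph{The criterion.} Extend $\otimes f_{\Phi_v}\mapsto\cE(\Phi,\chi_s)$ linearly to a map $f\mapsto\cE(f)$ on meromorphic sections. Then $\cM_\chi$ consists of the forms $\Res_{s=0}\cE(f)$, and $\cE(f)_T(1)=cL_E(\chi_s)\ell(f)$. At an unramified place, the Hecke operator of $d(\varpi)$ acts by
\begin{equation}\label{eigen}
(q+\dots+q^{n-1})\chi_s(\varpi)+\chi_s(\varpi)^{1-n}.
\end{equation}
Its derivative at $s=0$ is non-zero for large $q$, because $q^{-n\Re\chi}(q+\dots+q^{n-1})$ tends to $0$, $1$ or $\infty$, and not to $n-1$. So polynomials in this operator give multiplication by $s$ to any order. It follows that $\Res\cE(f)$ is toroidal for $E$ if and only if $f\in L_E(\chi_s)^{-1}J_E$.

Choose $K_v$-stable complements $D'_v$ of $D_v$. Using flat sections, put
\[
J_\Sigma=\bigotimes_{v\in\Sigma}sRD_v'\otimes\bigotimes_{v\notin\Sigma}RD_v .
\]
Then $J_E=\bigoplus_\Sigma s^{-e_E(\chi,\Sigma)}J_\Sigma$. Hence $\Res\cE(f)$ is $\fE$-toroidal if and only if
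\begin{equation}\label{crit}
f\in\bigoplus_\Sigma s^{-M(\chi,\Sigma)}J_\Sigma .
\end{equation}
Elements of $J_\Sigma$ are $R$-combinations of sections coming from functions $\Phi$ as in the theorem. Conversely, for any such $\Phi$, the integral \eqref{hecke} vanishes to order at least $M(\chi,\Sigma)$. This proves the theorem inside $\cM_\chi$.

\medskip
\emph{Separating the characters.} By \eqref{eigen} and linear independence of Hecke characters, Hecke operators separate the $\cM_\chi$, except for the pairs $\{\chi,\chi\nm\}$ with $\chi^n=1$. For such $\chi$, let $\varphi_0+\varphi_1$ be $\fE$-toroidal, with $\varphi_0=\Res\cE(f)\in\cM_\chi$ and $\varphi_1\in\cM_{\chi\nm}$.

Now $D_v$ is spanned by $\chi_v\circ\det$. The infinite-dimensional constituents of $I(\chi_v)$ and $I(\chi_v\nm)$ are not isomorphic. At finite places they have different multisegments \cite{Zel}. At infinite places, the element $e_{12}e_{33}-e_{13}e_{32}$ of the enveloping algebra acts on $I(\chi_v)$ as $(d\chi_v-1)e_{12}$, which distinguishes them. So the module generated by $(\varphi_0)_T=-(\varphi_1)_T$ has no $K$-type other than $\chi\circ\det$. Therefore the components $f_\Sigma$ with $\Sigma\ne\emptyset$ satisfy \eqref{crit}, and the same holds for all Hecke translates of $f$.

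Write $f_\emptyset=rf^\circ$, where $f^\circ$ generates $J_\emptyset$. Given $E\in\fE$, there is a place $v$ with $\ord L_E(\chi)+e_E(\chi,\{v\})=0$: take any $v$ if $\chi\circ N_{E/F}=1$, and otherwise one above which this character is non-trivial. Since $J_v/sJ_v$ has no one-dimensional submodule, some Hecke translate of $f^\circ$ lies in $J_{\{v\}}\setminus sJ_{\{v\}}$. Thus $r\in R$.

So $\varphi_0$ is a combination of the listed forms and $\chi\circ\det$. By symmetry, so is $\varphi_1$. What remains of their sum is a toroidal multiple of $\chi\circ\det$. It lies in $\cM_\chi$, which has been treated.
\end{proof}

\section{An application of Poisson summation: toroidal forms are minimal}

\begin{thm}\label{min}
Every $\fE$-toroidal function $\varphi\in\mathcal C$ is minimal.
\end{thm}

We add to $S_0$ a place at which $E_v$ is a field. This only shrinks $\fE$.

\begin{notation}
For a Schwartz--Bruhat function $h=\otimes h_v$ on $\fg(\A)$, put
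\[
\widehat h(Y)=\int h(X)\overline\psi(\tr XY)\,dX,\qquad
\theta_h(g)=\sum_{X\in\fg(F)}h(g^{-1}Xg)=\theta_{\widehat h}(g).
\]
Let $\theta_{h,P}$ be the subsum over the $X$ with characteristic polynomial $P$. For $v\in S_0$, call $h_v$ \emph{admissible} if $\widehat h_v$ is supported in the open cone $\{Y:F_v[Y]\cong E_v\}$. Call $h$ admissible if all these $h_v$ are. We say that $\varphi$ is \emph{orthogonal to $h_\infty$} if $\int_{[G]}\theta_h\varphi=0$ for all admissible $h$ with this archimedean component.
\end{notation}

\begin{lem}\label{theta}
Let $h$ be admissible and $\varphi\in\mathcal C$. Then $\sum_P|\theta_{h,P}|$ is rapidly decreasing, and
\begin{equation}\label{ell}
\int_{[G]}\theta_h\varphi=\sum_Y\int_{T_Y(\A)\backslash G(\A)}\widehat h(g^{-1}Yg)\varphi_{T_Y}(g)\,dg,
\end{equation}
where $Y$ runs over the conjugacy classes with $F[Y]\in\fE$ and $T_Y$ is the centralizer. If $\varphi$ is orthogonal to $h_\infty$, then $\int_{[G]}\theta_{h,P}\varphi=0$ for every $P$.
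\end{lem}

\begin{proof}
An element of a Siegel set is a positive diagonal matrix $a$, with all $a_j/a_{j+1}$ bounded below, times an element of a compact set. Let $\tau=a_i/a_{i+1}$ be the largest ratio. Let $\fp_i$ be the parabolic subalgebra of type $(i,n-i)$, with nilradical $\fn_i$. Conjugation by $a$ expands $\fg/\fp_i$ by a factor $\gg\tau$. So for any test function, the terms outside $\fp_i(F)$ contribute $O(\tau^{-A})$ in absolute value, for every $A$. The terms of $\theta_{\widehat h}$ have irreducible characteristic polynomial, so they are all of this kind. Unfolding gives \eqref{ell}.

On $\fp_i$ the characteristic polynomial is constant along cosets of $\fn_i$, and we apply Poisson summation to $h$ on each coset. The zero frequency vanishes, because $\widehat h$ vanishes on $g^{-1}\fp_i(\A)g$. The other frequencies are non-zero elements of $\fg/\fp_i$, so in total they contribute $O(\tau^{-A})$ in absolute value. This proves the rapid decrease.

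Finally, at a finite place outside $S_0$, multiply $h$ by the indicator function of the matrices whose characteristic polynomial is close to $P$. Shrink the neighbourhood and use dominated convergence.
\end{proof}

\begin{notation}
Let $B\in\GL_{n-2}$ be regular semisimple, let $m\ne0$, and put
\[
X_0=\diag(0,B,0)+me_{1n}.
\]
This matrix is regular. Its centralizer in $G$ is $C=HZ$, where $H$ is the centralizer of $B$ in $\GL_{n-2}$. We have
\begin{equation}\label{conj}
\nu^{-1}X_0\nu=\begin{pmatrix}0&-xB&m-xBz\\0&B&Bz\\0&0&0\end{pmatrix}.
\end{equation}
Locally or globally, put
\[
h_\omega(g)=\int_{Z\backslash N}h(g^{-1}\nu^{-1}X_0\nu g)\psi_\omega(\nu)\,d\nu,\qquad
\langle h,\Xi\rangle_\omega=\int_{N\backslash G}h_\omega\,\Xi ,
\]
for smooth $\Xi$ of moderate growth with $\Xi(\nu g)=\psi_\omega(\nu)\Xi(g)$.

The orbit of $X_0$ is closed in the set of regular matrices. So every $f\in C_c^\infty(G(F_v))$ has a \emph{lift}: a function $h_v$, compactly supported in the regular matrices, with $h_v(g^{-1}X_0g)=\int_Cf(cg)\,dc$. Suppose that $f=\mu*f_0$ with $\mu\in C_c^\infty(N(F_v))$, which is no restriction at a finite place, and put $\widehat\mu(\omega)=\int\mu\psi_\omega$. Then $h_{v,\omega}=0$ if $\widehat\mu$ vanishes on the $H$-orbit of $\omega$. If $\alpha$ and $\beta$ are cyclic for $B$, then $t\mapsto\omega^t$ is a closed embedding of $H$, and unfolding gives
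\begin{equation}\label{pair}
\langle h_v,\Xi\rangle_\omega=\int_{H(F_v)}(\rho(f)\Xi)(t)\,dt=\int_{H(F_v)}\widehat\mu(\omega^t)(\rho(f_0)\Xi)(t)\,dt .
\end{equation}
\end{notation}

The next lemma shows that admissibility costs nothing.

\begin{lem}\label{local}
Let $v\in S_0$ and let $\omega$ be non-degenerate. There is a non-empty open set $\mathcal U_v$ of regular semisimple $B\in\GL_{n-2}(F_v)$, all with $\beta B^{-1}\alpha\neq0$, with the following property. Let $B\in\mathcal U_v$, let $K'$ be a compact open subgroup, let $\lambda\in F_v$ be sufficiently large, and put $m=\lambda^2\beta B^{-1}\alpha$. Then some admissible $h_v$ satisfies $\langle h_v,\Xi\rangle_\omega=\Xi(1)$ for all right $K'$-invariant $\Xi$.
\end{lem}

\begin{proof}
\emph{Choice of $B$.} Put
\[
X_1=\begin{pmatrix}0&-\beta&0\\0&B&\alpha\\0&0&0\end{pmatrix},\qquad Y=X_1+\varepsilon e_{n1}.
\]
The characteristic polynomial of $Y$ is $t^2\det(t-B)+\varepsilon Q(t)$, where $Q(t)=\beta\operatorname{adj}(t-B)\alpha$. Non-degenerate pairs with given $\beta\alpha$ form one $\GL_{n-2}(F_v)$-orbit. So, using companion matrices, we can prescribe $\det(t-B)$ and take for $Q$ any non-zero polynomial of degree $\le n-3$ whose coefficient of $t^{n-3}$ is $\beta\alpha$.

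Take an invertible generator of $E_v$, with characteristic polynomial $P$. If $n=4$ and $\beta\alpha\ne0$, choose it with $P'(0)\ne0$. Otherwise choose it with inverse of trace zero, so that $P'(0)=0$. In each case we can solve $\varepsilon Q\equiv P\bmod t^2$ with $\varepsilon\neq0$, and so arrange $F_v[Y]\cong E_v$. This is an open condition on $B$. We obtain $\mathcal U_v$ by adding the dense open conditions that $B$ be invertible and regular semisimple, that $\alpha,\beta$ be cyclic, and that $\beta B^{-1}\alpha\ne0$.

\medskip
\emph{The test function.} Let $K_k$ be the principal congruence subgroup of level $\varpi^k$. Write $g\in K_k$ as $\nu\bar p$, with $\nu\in N\cap K_k$ and $\bar p$ in the opposite parabolic subgroup, and put $l(g)=x\alpha+\beta z$. Put also $b(g)=\tr(g^{-1}X_1gY)$. Since $[Y,X_1]=\varepsilon[e_{n1},X_1]$, a direct computation shows that $l+b/\varepsilon$ has differential zero at $1$.

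Let $f_1=\overline\psi(\lambda l)1_{K_k}$. Define $h_1$ on the orbit of $X_1$ by integrating $f_1$ over the centralizer of $X_1$. For large $\lambda$, the function $1_{K_k}\overline\psi(\lambda(l+b/\varepsilon))$ is right invariant under $K_j$, where $q^j\asymp|\lambda|q^{-k}$. Hence
\[
\eta(X)=h_1(X)\,\overline\psi(\lambda\varepsilon^{-1}\tr XY)
\]
is invariant under conjugation by $K_j$. The orbit is a submanifold near $X_1$, and the orbit map is a submersion onto it. So $\eta$ extends to a function on $\fg(F_v)$ that is supported near $X_1$ and invariant under translation by $\varpi^{j+c}\fg(O_v)$, with $c$ independent of $k$ and $\lambda$. This extends $h_1$, and $\widehat h_1$ is supported in $\lambda\varepsilon^{-1}(Y+O(q^{-k}))$. Fix $k$ so large that this makes $h_1$ admissible and that $K_k\subset K'$.

\medskip
\emph{The pairing.} Put $a=\diag(\lambda,1,\lambda^{-1})$, and let $\nu_0\in N$ have $x=\beta B^{-1}$ and $z=B^{-1}\alpha$. By \eqref{conj}, $X_1=(a\nu_0)^{-1}X_0(a\nu_0)$. So the admissible function $h_v(X)=h_1(a^{-1}Xa)$ is a multiple of a lift of $f(g)=f_1(\nu_0^{-1}a^{-1}ga)$. Since $a\bar pa^{-1}\in K'$,
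\[
(\rho(f)\Xi)(t)=\Xi(t)\,\psi\bigl(\lambda\beta B^{-1}(t+t^{-1})\alpha\bigr)\int_{N\cap K_k}\psi_{\lambda(\omega^t-\omega)}(\nu)\,d\nu
\]
up to a positive constant. The integral is non-negative, is positive near $t=1$, and vanishes unless $t=1+O(q^k/|\lambda|)$. For such $t$ we have $t+t^{-1}=2+O(q^{2k}/|\lambda|^2)$. So for large $\lambda$ the middle factor is constant and $\Xi(t)=\Xi(1)$. Now apply \eqref{pair} and rescale $h_v$.
\end{proof}

\begin{prop}\label{key}
Let $\varphi\in\mathcal C$, and let $\omega$ be rational and non-degenerate. Let $B\in\GL_{n-2}(F)$ have irreducible characteristic polynomial and lie in $\mathcal U_v$ for all $v\in S_0$. Let $m=\lambda^2\beta B^{-1}\alpha$, with $\lambda\in F$ sufficiently large at all $v\in S_0$. Then for every $h_\infty$ to which $\varphi$ is orthogonal,
\[
\langle h_\infty,\varphi_\omega|_{G(F_\infty)}\rangle_\omega=0 .
\]
\end{prop}

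\begin{proof}
\emph{Choice of $h$.} At $S_0$ use Lemma \ref{local}. Choose a non-empty finite set $S_1$ of further finite places such that, at all remaining finite places, $\varphi$ and $\psi$ are unramified, $B$ is integral, $m$, $\det B$ and $\disc B$ are units, and $\alpha$, $\beta$ each generate $O_v^{n-2}$ over $O_v[B]$.

For $v\in S_1$, let $h_v$ lift $\mu_v*1_{K'_v}$, where $K'_v$ fixes $\varphi$ and $\widehat\mu_v$ is the indicator function of a small neighbourhood of $\omega$. By \eqref{pair}, the pairing with $h_v$ is a positive multiple of evaluation at $1$. Moreover $h_{v,\omega'}=0$ for degenerate $\omega'$.

At the remaining places take $h_v=1_{\fg(O_v)}$. An $X_0$-stable lattice is the direct sum of a fractional $O_v[B]$-ideal and a stable lattice in $\ker X_0^2$. So $g^{-1}X_0g$ is integral exactly when $g\in C\,d(y)K_v$ with $|y|\ge1$. Thus $h_{v,\omega}$ is supported on the sets $Nt\,d(y)K_v$ with $t\in H$, $|y|\geq1$ and $(yt^{-1}\alpha,\beta t)$ integral. This forces $t$ and $y$ to be units, and the pairing is again evaluation at $1$. It therefore suffices to prove that the global pairing $\langle h,\varphi_\omega\rangle_\omega$ is zero.

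\medskip
\emph{Unfolding.} Let $P=t^2\det(t-B)$. Only regular matrices contribute to $\theta_{h,P}$, and they are conjugate to $X_0$. Poisson summation on $Z\backslash N$ gives
\[
\theta_{h,P}(g)=\sum_{\gamma\in H(F)N(F)\backslash G(F)}\ \sum_{\omega'\text{ non-degenerate}}h_{\omega'}(\gamma g).
\]
The group $H(F)$ acts freely on these $\omega'$. So Lemma \ref{theta} gives
\begin{equation}\label{sum}
\sum_{\omega'\bmod H(F)}\langle h,\varphi_{\omega'}\rangle_{\omega'}=0,
\end{equation}
provided that the unfolding converges absolutely.

To check this, write $g=\nu t\,d(y)pk$ with $t\in H(\A)$, $y\in\A^\times$, $p\in H(\A)\backslash\GL_{n-2}(\A)$ and $k\in K$. By \eqref{conj}, $|y|^{2-n}h_{\omega'}(t\,d(y)pk)$ is a Schwartz--Bruhat function of $(yt^{-1}\alpha',\beta't,y^{-1})$. It decreases rapidly in $p$, since the conjugacy class of $B$ is closed. As $F[B]$ is a field, the usual estimate for theta series bounds the sum over $\alpha',\beta'\ne0$ by
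\[
(|y|^{n-2}|\det t|^{-1})^{-A_1}|\det t|^{-A_2}\qquad(\text{any }A_1,A_2>1)
\]
times a Schwartz--Bruhat function of $y^{-1}$ and a rapidly decreasing function of $p$. The growth of $\varphi$ costs only fixed powers of $|\det t|^{\pm1}$, $|y|^{\pm1}$ and $\|p\|$. Take $A_1$ large, and take $A_2-A_1$ large positive or large negative according as $|\det t|\ge1$ or not. Then the integral over $[H]$ converges, and that over $y$ is a convergent Tate integral.

\medskip
\emph{Isolating $\omega$.} The $H$-invariant map $\xi(\omega')=(\beta'B^i\alpha')_{0\le i\le n-3}$ separates the orbits in \eqref{sum}. At one $v\in S_1$, multiply $\widehat\mu_v$ by the indicator function of the set where $\xi$ is close to $\xi(\omega)$. This keeps the terms of \eqref{sum} in that set and deletes the others. Shrinking the neighbourhood leaves only the term $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{min}]
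By \eqref{ell}, $\varphi$ is orthogonal to every $h_\infty$. Given a non-degenerate $\omega$, weak approximation provides $B$ and $\lambda$ as in Proposition \ref{key}. By \eqref{pair},
\[
\int_{H(F_\infty)}\widehat\mu(\omega^t)(\rho(f_0)\varphi_\omega)(t)\,dt=0
\]
for all archimedean $\mu$ and $f_0$. The $\widehat\mu$ are dense in the Schwartz space, so $\varphi_\omega(1)=0$. Apply this to all translates of $\varphi$.
\end{proof}

\section{Minimal automorphic forms are Eisenstein series}\label{smin}

\begin{thm}\label{mineis}
The space of minimal automorphic forms is $\cM$.
\end{thm}

\begin{proof}
We attach to a minimal form $\varphi$ a finite set $\cX$ of characters, and remove its elements by subtracting Eisenstein series.

\medskip
\emph{Rank one coefficients.} Call $2,\dots,n-1$ the middle indices. For a set $I$ of them, let $N_I$ be the abelian group generated by $Z$, the $u_{in}$ with $i\in I$, and the $u_{1j}$ with middle $j\notin I$. Put $V_I(g)=\int_{[N_I]}\varphi(ug)\overline\psi(u_{1,n})\,du$, where $u_{1,n}$ is the corner entry of $u$. Fourier expansion gives, for $i\in I$,
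\begin{equation}\label{exch}
V_{I\setminus i}(u_{in}(z)g)=\int_\A V_I(u_{1i}(x)g)\psi(xz)\,dx ,
\end{equation}
with a Schwartz--Bruhat integrand. Write $V=V_{\{2,\dots,n-1\}}$ and $V'=V_{\{3,\dots,n-1\}}$.

After interchanging the indices $1$ and $2$, the function $V$ becomes $\sum_\alpha\varphi_{(\alpha,\beta)}=\varphi_{(0,\beta)}$ with $\beta=(1,0,\dots,0)$. Hence $V$ is left invariant under $u_{ij}(\A)$ for middle $i$ and $j\ne i,n$. Symmetrically, $V_\emptyset$ is left invariant under $u_{ji}(\A)$ for middle $i$ and $j\ne i,1$. By \eqref{exch}, $V'(g)=\int V_\emptyset(\prod_{3\le j<n}u_{jn}(z_j)g)\,dz$. So $V'$ is left invariant under all $u_{j2}(\A)$.

The middle $\GL_{n-2}(\A)$ acts on $V$ from the left through the determinant; call this action $\sigma$. It generates a finite-dimensional space, since constant terms of $\varphi$ are automorphic forms. Let $\cX$ be the set of its generalized eigencharacters. By \eqref{exch}, the second diagonal entry acts on $V'$ with exponents $\chi\nm^{-1}$, $\chi\in\cX$, and $\cX(\varphi^*)=\cX(\varphi)^\vee$.

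Let $U$ be the unipotent radical of type $(n-1,1)$. We call the exponents of $\diag(1,\dots,1,b)$ on the constant term $\varphi_U$ the \emph{last exponents}. If $\cX$ is empty, then $\varphi=\varphi_U$. So $\varphi$ is $\SL_n(\A)$-invariant and lies in $\cM$.

Poisson summation in the last coordinate of \eqref{eis} shows that $\cE(\Phi,\chi)$ is minimal with $\cX\subset\{\chi\}$. It also shows that its constant term along $U$ is the inducing section plus a term with last exponent $\chi\nm^{-1}$.

\medskip
\emph{A Hecke relation.} Let $\varphi$ and $\psi$ be unramified at $v$, and let $g_v=1$. We claim that
\begin{equation}\label{rel}
V(d(\varpi)g)=\bigl(\sigma(\varpi)+q^{-1}\sigma(\varpi)^{1-n}\bigr)V(g).
\end{equation}
Put $\widetilde V=\int_{F_v}V(u_{12}(x)\,\cdot\,)\,dx$. By \eqref{exch} and Fourier inversion, $\widetilde V$ is left $u_{n2}(F_v)$-invariant and $V=\int_{F_v}\widetilde V(u_{2n}(z)\,\cdot\,)\,dz$. Both functions vanish at $ag$ for diagonal $a\in G(F_v)$ with $|a_1/a_n|>1$. The Iwasawa decomposition in $\GL_2$ therefore gives
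\begin{align*}
\widetilde V(d(\varpi)g)&=q^{-1}V(d(\varpi)g)+(1-q^{-1})\sigma(\varpi)V(g),\\
V(d(\varpi)g)&=\widetilde V(d(\varpi)g)+(q-1)q^{-2}\sigma(\varpi)^{1-n}V(g),
\end{align*}
and \eqref{rel} follows.

\medskip
\emph{If $\chi\in\cX$ and $\Re\chi\ge\frac12$, then $\chi^{1-n}$ is a last exponent.} The function $V$ is the Whittaker coefficient, for the $\GL_2$ on the indices $1,n$, of a constant term of $\varphi$ of type $(n-2,2)$. Translate by $K$, take a suitable combination of translates by the middle block, and restrict to $\GL_2$. This gives an automorphic form $\xi$ on $\GL_2$ whose Whittaker function $W\ne0$ has central character $\chi^{2-n}$ and satisfies \eqref{rel} with $\sigma=\chi$.

Let $T_v$ be the usual Hecke operator, and $c_v=q\chi(\varpi)+\chi(\varpi)^{1-n}$. Then $(T_v-c_v)W$ vanishes where $g_v=1$. As in the Atkin--Lehner lemma, $(T_v-c_v)\xi$ is then invariant under $u_{1n}(\varpi^{-1}O_v)$ as well as $\GL_2(O_v)$, hence under $\SL_2(F_v)$. So $(T_v-c_v)W=0$, and we may replace $\xi$ by its generalized eigencomponent for $\chi^{2-n}$ and the $c_v$.

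The constant term of $\xi$ can now only have the unnormalized exponents $(\chi,\chi^{1-n})$ and $(\chi^{1-n}\nm,\chi\nm^{-1})$. Suppose that the first is absent. Since $1-\frac n2\Re\chi<\frac12$, the form $\xi$ is then square integrable modulo the centre, up to a twist and powers of $\log|\det|$. So, up to these factors, it is a sum of cusp forms and characters. No cusp form has the eigenvalues $c_v$ \cite[II, Theorem 4.4]{JS}. This contradicts $W\ne0$.

\medskip
\emph{Induction on $|\cX|$.} Choose $\chi\in\cX$ with $|\Re\chi-\frac12|$ maximal. Replacing $\varphi$ by $\varphi^*$ if necessary, assume $\Re\chi\ge\frac12$. For $\chi'\in\cX$ we have $1-\Re\chi'\le\Re\chi<(n-1)\Re\chi$, so $\chi'\nm^{-1}\ne\chi^{1-n}$.

After moving the index $2$ to the end, $V'$ is a non-trivial Fourier coefficient of $\varphi_U$ along the last column of $\GL_{n-1}$. So the component of $\varphi_U$ with last exponent $\chi^{1-n}$ has no such coefficient, and is left $\SL_{n-1}(\A)$-invariant. It is therefore a finite sum of residues of meromorphic sections of spaces $I(\chi''\nm^s)$ with $\chi''^{\,n-1}=\chi^{n-1}$. Subtract from $\varphi$ the residues of the corresponding Eisenstein series. The difference is minimal and does not have the last exponent $\chi^{1-n}$. By the previous step, its set of characters contains no such $\chi''$, so it lies in $\cX\setminus\{\chi\}$.
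\end{proof}

\section{An application of the nilpotent orbit: common zeros}\label{szeros}

\begin{thm}\label{zeros}
The numbers $M(\chi,\Sigma)$ satisfy part \textup{(3)} of the main theorem.
\end{thm}

\begin{proof}
Let first $\Re\chi\le0$ and let $\fE$ consist of all fields of degree $n$. Then $\ord L_E(\chi)=0$ unless $\chi\circ N_{E/F}=1$. That happens for some $E$ exactly when $\chi^n=1$, and then $\ord L_E+e_E=|\Sigma|-1$. The number $e_E$ is at least the number of $v\in\Sigma$ at which $L(\chi_v)$ has a pole, with equality for an $S_n$-field split at $\Sigma$. This gives the stated values.

Let now $0<\Re\chi\le\frac12$, so that $M=\min_E\ord L_E(\chi)$. For $n\le4$, the permutation representation minus the trivial one is a sum of monomial representations \cite{Uch,vdW}. So $L_E/L$ is a product of Hecke $L$-series, and $M\ge\ord L(\chi)$.

For the upper bound we may enlarge $S_0$ as in Section 4. Let $h$ be admissible and $\Phi$ arbitrary. By \eqref{hecke} and Lemma \ref{theta},
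\[
\mathcal Z(\chi)=\int_{[G]}\theta_{h,t^n}(g)\,\cE(g,\Phi,\chi)\,dg
\]
vanishes to order at least $M$. We choose $h$ and $\Phi$ so that its order is $\ord L(\chi)$.

Put $\eta=\chi\nm^{-1}$, $e=\sum e_{i,i+1}$ and $x_0=(1,0,\dots,0)$. Choose a finite place $u\notin S_0$; if $\eta^2\nm\neq1$, choose it so that this character is non-trivial at $u$. Let $h_u$ and $\Phi_u$ be the indicator functions of small neighbourhoods of $e$ and $x_0$. Then only pairs $(X,x)$ with $x$ cyclic for $X$ contribute, and these form one free $\GL_n(F)$-orbit. So for large real part, $\mathcal Z$ is the product of the integrals
\[
\mathcal Z_v=\int_{\GL_n(F_v)}h_v(g^{-1}eg)\Phi_v(x_0g)\chi_v(\det g)\,dg .
\]
Here $\mathcal Z_u$ is a non-zero constant. Let $\fn$ be the strictly upper triangular matrices. The Iwasawa decomposition gives, up to a constant,
\[
\mathcal Z_v=\int_{K_v}\chi_v(\det k)\int_{F_v^n}\Phi_v(xk)\eta_v^n(x_1)\,dx\int_{\fn}h_v(k^{-1}Xk)\prod_{i<n}\eta_v^{n-i}(X_{i,i+1})\,dX\,dk ,
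\]
with $K_v$ now taken in $\GL_n$. For unramified data this is $\prod_{j=1}^nL(\eta_v^j\nm)$.

At the other places $v\ne u$, apply Tate's local functional equation in $x_1$ and the $X_{i,i+1}$. This produces $\prod_jL(\eta_v^j\nm)/L(\eta_v^{-j})$, times $\epsilon$-factors, times an integral of $\widehat h_v\otimes\widehat\Phi_v$. The integral runs over the $K_v$-conjugates of the pairs $(Y,y)$, where $Y$ is upper Hessenberg with non-zero subdiagonal entries and $y$ is a non-zero multiple of the first basis vector. A matrix with a cyclic vector determines its Hessenberg flag. So this is an integral against a nowhere vanishing density on the open set of cyclic pairs. It is entire and non-zero at $\chi$ if $\widehat h_v$ and $\widehat\Phi_v$ are small bumps at a cyclic pair, and we can choose $h_v$ admissible in this way. Also, $L(\eta_v^{-j})$ is finite, since $\Re\eta<0$.

Hence $\ord\mathcal Z=\sum_{j=1}^n\ord L^{\{u\}}(\eta^j\nm)$. The term $j=1$ is $\ord L(\chi)$. For $j\ge3$ the real part is negative and the term is zero. For $j=2$ the real part is at most $0$, and the term is zero by the choice of $u$; if the character is trivial, removing the factor at $u$ cancels the pole.
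\end{proof}

\section{An application of Whittaker functions: Maass forms on compact flats}

Let $F=\Q$, and let $A$ be the diagonal torus of $G(\R)$. A \emph{Maass cusp form} is a right $K_\infty$-invariant cusp form. If $E$ is totally real and $g_\infty^{-1}T(\R)g_\infty=A$, then $T(\A)g$ projects to a finite union of compact maximal flats in the locally symmetric space. We call this a \emph{packet}. The period of $\varphi$ over it is $\varphi_T(g)$.

\begin{thm}\label{flats}
A Maass cusp form $\varphi$ whose periods vanish over all packets attached to totally real fields in $\fE$ is zero.
\end{thm}

\begin{proof}
Enlarge $S_0$ as in Section 4. The hypothesis is preserved by translation at the finite places. So by strong multiplicity one we may assume that $\varphi\ne0$ lies in an irreducible cuspidal representation. Then $\varphi=\rho(f_1)\varphi$ for some bi-$K_\infty$-invariant $f_1\in C_c^\infty(G(\R))$.

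\medskip
\emph{The available test functions.} Let $\fp$ be the space of real symmetric matrices, and write $X^+=(X+{}^tX)/2$. Let $\eta\in C_c^\infty(\fp)$ be $K_\infty$-invariant and supported where $\disc\ne0$. Let $\kappa$ be its inverse Fourier transform on $\fp$. Define $\widehat h_\infty$ as the push-forward of $f_1(g)\eta(Y)\,dg\,dY$ under the submersion $(g,Y)\mapsto g^{-1}Yg$. Then \eqref{ell} involves only periods of $\rho(f_1)\varphi=\varphi$ over packets. So $\varphi$ is orthogonal to
\[
h_\infty(X)=\int f_1(g)\kappa\bigl((gXg^{-1})^+\bigr)\,dg .
\]

Take $\omega$ with $\psi_\omega(\nu)=\psi(\nu_{12}+\nu_{n-1,n})$. Take $B$ and $m$ as in Proposition \ref{key}, with $p^{-1}Bp$ diagonal for some $p\in\GL_{n-2}(\R)$. By weak approximation, such $p$ are dense, and for fixed $B$ we can let $m\to0$ in $\R$. Put $\Psi(g)=\int_{H(\R)}\varphi_\omega(tg)\,dt$. Integration by parts along $N$ gives, for every $j$,
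\begin{equation}\label{decay}
\varphi_\omega(t\,d(y)g)\ll_j\|g\|^{c_j}\bigl(1+|yt^{-1}\alpha|+|\beta t|\bigr)^{-j}.
\end{equation}
So $\Psi(d(y)g)$ is of polynomial growth in $g$, decreases rapidly as $y\to\infty$, and grows at most like a power of $\log|y|$ as $y\to0$. Since $|X|^2=2|X^+|^2-\tr X^2$, the function $\kappa(X^+)$ decreases rapidly on the orbit of $X_0$. We can therefore move $f_1$ onto $\Psi$, and Proposition \ref{key} becomes
\[
\int_{C(\R)\backslash G(\R)}\kappa\bigl((g^{-1}X_0g)^+\bigr)\Psi(g)\,dg=0 .
\]

Put $\Delta=\diag(0,p^{-1}Bp,0)$. For $U\in\fn$, write $\Delta+U=\nu_U^{-1}(\Delta+c(U)e_{1n})\nu_U$. Here $\nu_U$ is upper unipotent and polynomial in $U$, $\nu_0=1$, and $c(U)$ is $U_{1n}$ plus terms of higher degree. In Iwasawa coordinates the identity reads
\begin{equation}\label{schur}
\int_{\fn}\kappa(\Delta+U^+)\,\Psi\bigl(p\,d(m/c(U))\nu_U\bigr)\,dU=0 .
\end{equation}

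\medskip
\emph{Concentrating at $\Delta$.} As a function of $\eta$, the left side of \eqref{schur} is a $K_\infty$-invariant tempered distribution supported on $\{\disc=0\}$, of order bounded independently of $m$. So for some $k$, \eqref{schur} also holds for $\eta(Y)=\disc(Y)^ke^{-\pi\delta^2|Y|^2}$ and every $\delta>0$. For this $\eta$, the value $\kappa(\Delta+\delta U^+)$ is a constant multiple of
\[
e^{-\pi|U|^2/2}\int_{\fp}\disc\bigl(\Delta+\delta(U^++iY)\bigr)^ke^{-\pi|Y|^2}\,dY .
\]
Exactly two eigenvalues of $\Delta$ coincide. So $\delta^{-2}\disc(\Delta+\delta X)$, for symmetric $X$, tends to a non-zero multiple of $(X_{11}-X_{nn})^2+4X_{1n}^2$ as $\delta\to0$. Hence $\delta^{-2k}$ times the last integral tends to an even polynomial $Q(U_{1n})$ of degree $2k$.

Fix $r>0$, put $\delta=|m|/r$, replace $U$ by $\delta U$ in \eqref{schur}, and let $m\to0$. Dominated convergence gives
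\[
\int_\R Q(u)e^{-\pi u^2/2}\,\Psi(p\,d(r/u))\,du=0\qquad\text{for all }r>0 .
\]
The function $\Psi(p\,d(y))$ is even in $y$. Taking Mellin transforms shows that it is zero.

\medskip
\emph{Passing to the Whittaker function.} Let $A'$ be the diagonal torus of $\GL_{n-2}(\R)$. We have shown that $\int_{A'}\varphi_\omega(\diag(y,pt,1))\,dt=0$. By continuity, this holds whenever $p^{-1}\alpha$ and $\beta p$ have no zero entry. It also holds for all translates of $\varphi$ at the finite places. The upper unipotent group $N'$ of $\GL_{n-2}$ fixes $\omega$, so by \eqref{decay} we may integrate over $[N']$ against a generic character. Since $\varphi$ is generic, the spherical Whittaker function $W$ of its archimedean component satisfies
\begin{equation}\label{radon}
\int_{A'/\R^\times}w_y(pt)\,dt=0\ \text{ for almost all }p,\qquad w_y(p):=\int_{\R^\times}W(\diag(y,zp,1))\,d^\times z .
\end{equation}

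We claim that $w_y=0$. For $n=3$ there is nothing to prove. In general, $W(a)$ decreases rapidly when some $a_i/a_{i+1}$ is large, and here the product of these ratios is fixed. So $w_y$ decreases rapidly on $N'\backslash\PGL_{n-2}(\R)$. Pair \eqref{radon} with a tempered spherical Whittaker function $W'_\lambda$ of this group. We obtain
\[
\langle w_y,W'_\lambda\rangle\int_{A'/\R^\times}\phi_\lambda(t)\,dt=0,
\]
where $\phi_\lambda$ is the spherical function. The interchange of integrals is justified by the standard bound for $W'_\lambda$ and the exponential decay of $\phi_0$ on $A'/\R^\times$. The second factor is analytic in $\lambda$ and positive at $\lambda=0$. So the first factor vanishes identically, and $w_y=0$ by the inversion formula for the spherical Whittaker transform \cite[Ch.\ 15]{Wall}.

\medskip
\emph{The contradiction.} Let $\delta_0$ be the modular character of the Borel subgroup. From $w_y=0$ we get, for all large $s$,
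\begin{equation}\label{mellin}
\int_AW(a)\delta_0(a)^{-1/2}|a_1/a_n|^s\,da=0 .
\end{equation}
Givental's formula \cite{Giv,GKLO} expresses $\delta_0^{-1/2}W$, up to a non-zero constant, as the integral of $e^{-\mathcal F(x)+l(x)}$ over the real arrays $(x_{k,i})_{1\le i\le k\le n}$ with $x_{n,i}=\log|a_i|+\text{const}_i$. Here $l$ is a complex linear form and
\[
\mathcal F(x)=\sum_{i\le k<n}\bigl(e^{x_{k+1,i}-x_{k,i}}+e^{x_{k,i}-x_{k+1,i+1}}\bigr).
\]
Shift $x_{k,i}$ by $(k-2i)\log s$. The integral \eqref{mellin} becomes a non-zero multiple of
\[
\int e^{-s(\mathcal F(x)-x_{n,1}+x_{n,n})}e^{l(x)}\,dx,
\]
taken over all arrays modulo constants. Regard the differences in $\mathcal F$ as the arrows of a connected graph. Every arrow lies on a path from $(n,1)$ to $(n,n)$, so $x_{n,1}-x_{n,n}$ is a combination of all the differences with positive coefficients. The phase is therefore proper and has positive definite Hessian. By Laplace's method the integral is non-zero for large $s$, contradicting \eqref{mellin}.
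\end{proof}

\end{document}
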